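\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Linear waste of First Fit and Best Fit]{Linear waste of First Fit and Best Fit bin packing for items from a skewed distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the space left unused when First Fit or Best Fit packs independent random items into bins of capacity one. For items uniform on $(0,b]$ we prove that this waste grows linearly for every $b<1$, outside an event of exponentially small probability. This confirms a conjecture going back to simulations from 1983, which had been verified only for Best Fit and $0.66\le b<2/3$. The result extends to all bounded non-increasing densities other than the uniform density on $(0,1]$, and to fine discrete approximations of them. The proof identifies the net drift of the packing over complete regeneration cycles and ends with a random walk estimate.
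\end{abstract}
\maketitle

\section{Introduction and Notation}
Cutting stock to length, filling storage blocks and assigning jobs to servers lead to the same on-line problem. Items of sizes $X_1,X_2,\dots\in(0,1]$ arrive one at a time, and each has to be placed immediately and permanently in a bin of capacity one. The unused capacity of a bin is called its \emph{gap}. The two classical algorithms are \emph{First Fit}, which takes the oldest bin with a sufficient gap, and \emph{Best Fit}, which takes a bin with the smallest sufficient gap. Both open a new bin only if they must. If $B_n$ bins are open after $n$ items, the \emph{waste} is the sum of all gaps,
\[
W_n=B_n-\sum_{t=1}^nX_t .
\]
In the worst case both algorithms use asymptotically $17/10$ times the optimal number of bins \cite{JDUGG}. We are concerned with independent random items. We write $U(a,b]$ for the uniform law on $(a,b]$ and $U\{j,k\}$ for the uniform law on $\{1/k,\dots,j/k\}$.

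For $U(0,1]$ both algorithms are asymptotically optimal \cite{BJLMM,Shor}. The expected waste is of order $n^{2/3}$ for First Fit \cite{CJSW97} and of order $n^{1/2}(\log n)^{3/4}$ for Best Fit \cite{Shor,LS}. For $U(0,b]$ with $b<1$ an optimal packing still wastes only $o(n)$. However, simulations beginning with \cite{BJLM} led to the conjecture that both algorithms satisfy
\begin{equation}\label{e:conj}
\liminf_{n\to\infty}\frac1n\,\EE[W_n]>0\qquad\text{for $U(0,b]$ and every }b\in(0,1);
\end{equation}
see \cite{CGJ,KM}. Much of the later work concerned the discrete laws $U\{j,k\}$. The expected waste is bounded if $j$ is at most about $\sqrt k$ \cite{CCG} and if $j=k-2$ \cite{KRS,AM}, whereas computer-assisted proofs give linear waste for Best Fit under $U\{8,11\}$ and $U\{9,12\}$ \cite{CJSW93}. The closest earlier result is due to Kenyon and Mitzenmacher \cite{KM}. They proved \eqref{e:conj} for Best Fit and $0.66\le b<2/3$, together with the analogue for $U\{j,k\}$ when $j/k$ lies in this range and $k$ is large. To our knowledge \eqref{e:conj} has remained open for Best Fit at all other $b$, and for First Fit at every $b$.

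We prove \eqref{e:conj} in full. Only the following two properties of the algorithm are used, and it may otherwise be randomized or depend on the past.
\begin{itemize}
\item[\textbf{R1)}] A new bin is opened only if the item fits into no open bin.
\item[\textbf{R2)}] An item is not put into a bin if it also fits into an older bin with a strictly smaller gap.
\end{itemize}
First Fit and Best Fit have both properties. For any such algorithm and any $b<1$, Theorem \ref{t:main} gives
\[
\PP(W_n\le cn)\le Ce^{-cn},
\]
and this estimate survives small perturbations of the item law. As consequences we obtain that the waste under $U(a,b]$ is linear if and only if $a+b\neq1$, that $U(0,1]$ is the only law with a bounded non-increasing density for which these algorithms are asymptotically optimal, and that the waste under $U\{j,k\}$ is linear for $\varepsilon\le j/k\le1-\varepsilon$ and $k\ge k_0(\varepsilon)$.

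Our final random walk estimate is suggested by, and our use of cycles resembles, the work of Kolb, Savov and W\"ubker \cite{KSW} on the fiber lay down process. There the radial coordinate has a drift of changing sign, dictated by a recurrent angle. The authors sum this drift over a complete cycle of the angle, show that the sum has negative mean, and obtain exponential bounds from a random walk. In a long packing there is a threshold $m$, the largest gap among the very old bins. The bins with gap at most $m$ form the slow coordinate. The bins with a larger gap play the part of the angle, and a cycle is complete when none of them is left. In contrast to \cite{KSW}, the threshold is random and cycles need not have finite mean length. We show that in the absence of linear waste they do. This restricts the possible values of $m$, and the restriction forces a suitable weighted sum of gaps to lose mass over a cycle, which is impossible.

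Two further ingredients have earlier sources. Averaging over the large gaps in order to see small gaps pile up is the strategy of \cite{CJSW93,KM}. Passing from a statement about all stationary regimes to one function with a uniform drift, by separation of convex sets, is familiar from persistence theory \cite{Sch}.

Section \ref{s:first} constructs the stationary limits of a packing and treats symmetric laws, for which the waste is sublinear. Section \ref{s:linear} contains the main theorem, its corollaries and the analysis of the cycles. Two standard facts are recalled in the Appendix.

\section{First Properties of the Packing Process}\label{s:first}
Throughout, $F$ is a distribution function on $(0,1]$ with a density $f$ satisfying the following assumption.
\begin{itemize}
\item[\textbf{A)}] $f$ is bounded by a constant $K$. There are $0\le a<b\le1$ such that $f$ vanishes outside $(a,b)$ and $f_c:=\inf_{(a,c]}f>0$ for every $c\in(a,b)$.
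\end{itemize}
We call $f$ \emph{symmetric} if $f(x)=f(1-x)$ for almost every $x$.

We need to allow general initial states and slightly perturbed inputs. For $\delta\ge0$, a \emph{$\delta$-run} consists of a filtration $(\mathcal F_t)_{t\ge0}$, a finite $\mathcal F_0$-measurable list of open bins ordered by age, items $X_t\in(0,1]$, and placements obeying R1) and R2). We require that $X_t$ and the bin receiving it are $\mathcal F_t$-measurable, and that almost surely
\begin{equation}\label{e:run}
\sup_x\bigl|\PP(X_t\le x\mid\mathcal F_{t-1})-F(x)\bigr|\le\delta,\qquad t\ge1 .
\end{equation}

A bin opened by the item $X_s$ gets the label $s$. The initial bins get the labels $0,-1,\dots$, from the youngest to the oldest. For $s\le t$ let $Y_t(s)$ be the gap of bin $s$ after step $t$, with $Y_t(s)=0$ if there is no such bin, and put
\[
O_t(s)=\max_{u\le s}Y_t(u).
\]
If $X_t$ is put into bin $s$, then $A_t=t-s$ is the age of this bin and $G_t$ is its gap just before step $t$. Thus $A_t=0$ means that a new bin is opened, and in that case $G_t=1$. For $\varphi\in C[0,1]$ with $\varphi(0)=0$ we set $V_t^\varphi=\sum_s\varphi(Y_t(s))$. Its increments are
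\begin{equation}\label{e:incr}
\Delta_t\varphi:=\varphi(G_t-X_t)-\varphi(G_t)\one_{\{A_t>0\}} .
\end{equation}

\subsection{Stationary Limits}
We record step $t$ by
\[
Z_t=\Bigl(X_t,\,G_t,\,A_t,\,\bigl(Y_t(t-i),O_t(t-i)\bigr)_{i\ge0}\Bigr).
\]
Letting $A_t$ take values in $\mathbb N_0\cup\{\infty\}$, this is a point of a compact metrizable product space. For $t\le0$ we give $Z_t$ an arbitrary fixed value.

Take a sequence of $\delta_r$-runs with $\delta_r\to0$ and integers $n_r\to\infty$. Let $\tau_r$ be uniform on $\{1,\dots,n_r\}$ and independent of the $r$-th run. The laws of $(Z_{\tau_r+t})_{t\in\mathbb Z}$ converge weakly along a subsequence. We call any such limit a \emph{stationary limit}, and denote its coordinates by the same letters. The function \eqref{e:incr} is continuous in $Z_t$, so along the subsequence
\begin{equation}\label{e:average}
\frac1{n_r}\,\EE\bigl[V^\varphi_{n_r}-V^\varphi_0\bigr]\longrightarrow\EE[\Delta_0\varphi].
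\end{equation}

In a stationary limit there is a \emph{labelled bin} for each $s\in\mathbb Z$ with $A_s=0$. It receives the items $X_t$ with $A_t=t-s$. Items with $A_t=\infty$ go to no labelled bin. Let $\mathcal G_t$ be the completion of $\sigma(Z_u:u\le t)$. The next proposition shows that the packing splits into two tiers.

\begin{proposition}\label{p:limit}
A stationary limit is a stationary sequence, and $X_t$ has law $F$ and is independent of $\mathcal G_{t-1}$. There is a shift-invariant random variable $m\in[a,1]$, measurable with respect to every $\mathcal G_t$, with the following properties. Call a labelled bin \emph{active} while its gap exceeds $m$. Then almost surely, for all $t$:
\begin{itemize}
\item[a)] The gap of a labelled bin is $1$ minus the sum of the items it has received. These gaps are pairwise distinct and differ from $0$ and $a$. For every $\varepsilon>0$ only finitely many of them exceed $m+\varepsilon$.
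\item[b)] We have $a<X_t<b$ and $X_t\le G_t$. Moreover $X_t$ differs from $m$ and from all gaps $Y_{t-1}(s)$.
\item[c)] If $X_t<m$, then $A_t>0$ and $G_t\le m$.
\item[d)] If $X_t>m$, then the item goes to an active bin if it fits into one, and opens a new bin otherwise. It does not go to an active bin if an older active bin has a gap in $(X_t,G_t)$.
\end{itemize}
In particular, an active bin contains only items from $(m,b)$, and there are no labelled bins if $m\ge b$.
\end{proposition}

\begin{proof}
\textit{Step 1:} The laws of $\tau_r$ and $\tau_r+1$ differ by $1/n_r$ in total variation, which gives stationarity. Let $h$ be a continuous function of finitely many $Z_u$ with $u<t$. Conditioning on $\tau_r$ and using \eqref{e:run}, we see that $\EE[h\cdot(\one_{\{X_t\le x\}}-F(x))]\to0$ for the shifted runs. The choice $h=1$ shows that $X_t$ has the continuous law $F$ in the limit. We may then pass to the limit for general $h$, and the independence follows.

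\textit{Step 2:} In a run, the gaps are updated as follows. If $A_t=0$, then $G_t=1$ and $Y_t(t)=1-X_t$; otherwise $Y_t(t)=0$. Let $s<t$. If $A_t=t-s$, then $G_t=Y_{t-1}(s)$ and $Y_t(s)=G_t-X_t$, and $A_s=0$ provided $s\ge1$; otherwise $Y_t(s)=Y_{t-1}(s)$. In addition $X_t\le G_t$, and
\begin{align}
&O_t(s)=\max\{O_t(s-1),Y_t(s)\}\quad(s\le t),\qquad O_t(s)\le O_{t-1}(s)\quad(s<t),\label{e:c1}\\
&A_t=0\ \Longrightarrow\ X_t\ge O_{t-1}(t-1),\label{e:c2}\\
&A_t>t-s>0\ \Longrightarrow\ G_t\le O_{t-1}(s),\label{e:c3}\\
&A_t=t-s>0,\ u<s\ \Longrightarrow\ Y_{t-1}(u)\notin(X_t,G_t)\ \text{ and }\ O_{t-1}(u)\notin(X_t,G_t).\label{e:c4}
\end{align}
Here \eqref{e:c2} follows from R1) and \eqref{e:c4} from R2). The finite values of $A_t$ are isolated points, so for fixed indices each of these relations defines a closed set. For the shifted runs its probability tends to one. By the portmanteau theorem all the relations hold almost surely in the limit, for all integer indices.

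\textit{Step 3:} By \eqref{e:c1}, $O_t(s)$ decreases to a limit $M_t$ as $s\to-\infty$, and $M_t\le M_{t-1}$. These two variables have the same law, so they agree almost surely. Let $M$ be the common value of all $M_t$ and put
\[
m=\max\{M,a\}.
\]
The first statement of a) is the update rule. The second holds because there are only countably many sums of finitely many items, and the items are independent with a density. The third follows from $Y_t(s)\le O_t(s)\to M$. Assertion b) follows from Steps 1 and 2.

Letting $s\to-\infty$ in \eqref{e:c3} shows that $A_t=\infty$ implies $G_t\le M$. Now let $X_t<m$. Since $X_t>a$, we have $m=M$, and \eqref{e:c2} excludes $A_t=0$. Suppose that $0<A_t<\infty$ and $G_t>M$. Then $O_{t-1}(u)\in[M,G_t)\subset(X_t,G_t)$ for all sufficiently negative $u$, contrary to \eqref{e:c4}. This proves c).

Finally let $X_t>m$. Then $G_t>m$, so $A_t<\infty$, and the receiving bin is new or active. If the item fits into an active bin, then $X_t<O_{t-1}(t-1)$ by b), and \eqref{e:c2} excludes a new bin. The last statement of d) is contained in \eqref{e:c4}.
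\end{proof}

\subsection{Symmetric Item Laws}
We first identify the laws that have to be excluded from the main theorem. For First Fit and Best Fit under $U(0,1]$ the following result is known in the much sharper form quoted in the introduction. We include a proof in order to cover all laws and algorithms considered here.

\begin{theorem}\label{t:sym}
Let $f$ be symmetric. Then $\EE[W_n]=o(n)$ for every $0$-run that starts without open bins.
\end{theorem}

\begin{proof}
The mean item size is $1/2$, so we have to show that $\limsup_n\EE[B_n]/n\le1/2$. This upper limit equals $\PP(A_1=0)$ in a suitable stationary limit. As $\PP(X_1>1/2)=1/2$, it suffices to prove that $\PP(A_1=0,\,X_1<1/2)=0$.

Fix $\varepsilon>0$, and put $\theta=m+\varepsilon$ and $H=\{\theta<1/2\}$. On $H$ we give an item of size $x$ the charge
\[
\chi(x)=\one_{\{1/2<x<1-\theta\}}-\one_{\{m<x<1/2\}} .
\]
By symmetry and independence, $\EE[\chi(X_0);H]\ge-K\varepsilon$. Let $C_s$ be the total charge that bin $s$ ever receives, with $C_s=0$ if there is no such bin. Charged items exceed $m$ and therefore go to labelled bins. By stationarity,
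\[
\EE[C_1;H]=\sum_{i\ge0}\EE[\chi(X_0);A_0=i,H]=\EE[\chi(X_0);H]\ge-K\varepsilon ,
\]
where all sums converge absolutely.

A bin contains at most one item of charge $+1$. If $C_s>0$, then bin $s$ receives such an item and no item from $(m,1/2)$. By Proposition \ref{p:limit} c) it then receives no other item at all, so its gap exceeds $\theta$ forever. By Lemma \ref{l:rec}, this almost surely happens either for no $s$ or for infinitely many $s<0$. The second alternative contradicts Proposition \ref{p:limit} a). Hence $C_1\le0$ on $H$.

Suppose that $A_1=0$ and $X_1<X_2<1/2$. Then $X_1$ exceeds $m$ and all gaps of the bins active at time $0$. So $X_2$ also goes to bin $1$, and $C_1\le-1$ on $H$. It follows that
\[
\PP\bigl(H,\ A_1=0,\ X_1<X_2<1/2\bigr)\le K\varepsilon .
\]
Letting $\varepsilon\downarrow0$ gives $\PP(A_1=0,\,X_1<X_2<1/2)=0$. Since $X_2$ is independent of $\mathcal G_1$, and $F(X_1)<F(1/2)$ almost surely on $\{X_1<1/2\}$, the claim follows.
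\end{proof}

\section{Linear Waste}\label{s:linear}
We now turn to laws which favour small items, in the following sense.
\begin{itemize}
\item[\textbf{B)}] $f(x)\ge f(1-x)$ for all $x\in(0,1/2)$, and $f$ is not symmetric.
\end{itemize}
If the waste were sublinear, gaps of any positive size would be used up as fast as they are created. Accordingly we call a stationary limit \emph{balanced} if $\EE[\Delta_0\varphi]=0$ for every $\varphi\in C[0,1]$ with $\varphi(0)=0$. By \eqref{e:incr} this means that $\PP(G_0-X_0\in J)=\PP(A_0>0,\,G_0\in J)$ for all Borel sets $J\subset(0,1]$. Since $X_0\le G_0$, a balanced limit satisfies
\begin{equation}\label{e:balance}
\PP(0<G_0-X_0\le g)\le F(g)\le Kg,\qquad 0\le g\le 1 .
\end{equation}

\begin{proposition}\label{p:unbalanced}
Under Assumptions A) and B), no stationary limit is balanced.
\end{proposition}

We postpone the proof and first deduce our main result.

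\begin{theorem}\label{t:main}
Let Assumptions A) and B) hold. There are constants $\delta,c,C>0$, depending only on $f$, such that every $\delta$-run starting without open bins satisfies
\[
\PP(W_n\le cn)\le Ce^{-cn}\qquad\text{for all }n\ge1 .
\]
In particular $\liminf_nW_n/n\ge c$ almost surely and $\liminf_n\EE[W_n]/n\ge c$.
\end{theorem}

\begin{proof}
\textit{Step 1:} Choose functions $\varphi_1,\varphi_2,\dots$, each vanishing near $0$, which are dense in $\{\varphi\in C[0,1]:\varphi(0)=0\}$. For $r\in\mathbb N$ let $\mathcal D_r\subset\mathbb R^r$ be the set of vectors
\[
\frac1r\Bigl(\EE\bigl[V_r^{\varphi_i}-V_0^{\varphi_i}\bigr]\Bigr)_{1\le i\le r}
\]
arising from $(1/r)$-runs with arbitrary initial bins. This set is convex, because we may choose between two runs by a coin toss at time $0$.

Suppose that $0$ lies in the closure of $\mathcal D_r$ for every $r$. For each $r$ pick a run whose vector has norm at most $1/r$, and pass to a stationary limit with $n_r=r$. By \eqref{e:average} we have $\EE[\Delta_0\varphi_i]=0$ for all $i$. So the limit is balanced, contrary to Proposition \ref{p:unbalanced}.

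We may therefore fix $r$ such that the point $v$ of $\overline{\mathcal D_r}$ nearest to the origin is non-zero. By convexity $v\cdot w\ge\gamma:=|v|^2$ for all $w\in\mathcal D_r$. With $\delta=1/r$ and $\varphi=\sum_{i\le r}v_i\varphi_i$, this says that
\begin{equation}\label{e:block}
\EE\bigl[V^\varphi_r-V^\varphi_0\bigr]\ge\gamma r\qquad\text{for every $\delta$-run.}
\end{equation}

\textit{Step 2:} Fix a $\delta$-run starting without open bins and put $\xi_l=V^\varphi_{lr}-V^\varphi_{(l-1)r}$. If we restart the run at time $(l-1)r$ and condition on an event of positive probability in $\mathcal F_{(l-1)r}$, we again obtain a $\delta$-run. Hence \eqref{e:block} gives
\[
\EE\bigl[\xi_l\mid\mathcal F_{(l-1)r}\bigr]\ge\gamma r,\qquad\text{while}\qquad|\xi_l|\le2r\|\varphi\|_\infty .
\]
Thus $V^\varphi_{lr}=\xi_1+\dots+\xi_l$ is a walk with bounded steps and positive drift. By Lemma \ref{l:azuma},
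\[
\PP\bigl(V^\varphi_{lr}\le\gamma lr/2\bigr)\le\exp\Bigl(-\frac{\gamma^2l}{128\|\varphi\|_\infty^2}\Bigr).
\]
Since $\varphi$ vanishes near $0$, there is an $L$ with $\varphi(g)\le Lg$ for all $g$. With $l=\lfloor n/r\rfloor$ we get $LW_n\ge V^\varphi_n\ge V_{lr}^\varphi-2r\|\varphi\|_\infty$, and the exponential bound follows. The almost sure statement is a consequence of the Borel--Cantelli lemma.
\end{proof}

In the corollaries the items are independent and identically distributed, the packing starts without open bins, and the algorithm is First Fit, Best Fit, or any other on-line algorithm obeying R1) and R2). We say that the waste is \emph{linear} if $\PP(W_n\le cn)\le Ce^{-cn}$ for some $c,C>0$ and all $n$.

\begin{corollary}\label{c:uniform}
Let $0\le a<b\le1$. Under $U(a,b]$ the waste is linear if $a+b\ne1$, and $\EE[W_n]=o(n)$ if $a+b=1$. In particular \eqref{e:conj} holds.
\end{corollary}

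\begin{proof}
If $a+b<1$, Assumptions A) and B) hold and Theorem \ref{t:main} applies. If $a+b=1$ we use Theorem \ref{t:sym}. If $a+b>1$, choose $b'$ with $\max\{a,1-a\}<b'<b$. An item in $(\max\{a,1-a\},b')$ cannot share its bin and leaves a gap of at least $1-b'$. The number of such items is binomial with a positive success probability, so every packing has linear waste.
\end{proof}

\begin{corollary}\label{c:monotone}
Let the items have a bounded non-increasing density on $(0,1]$, and let $\mathrm{OPT}_n$ be the least number of bins that can hold the first $n$ items. Unless the law is $U(0,1]$, the waste is linear and
\[
\liminf_{n\to\infty}\ \EE[B_n]/\EE[\mathrm{OPT}_n]>1 .
\]
\end{corollary}

\begin{proof}
Such a density satisfies A) with $a=0$, and it satisfies B) unless it is constant on $(0,1)$. For a non-increasing density it is known that $\EE[\mathrm{OPT}_n]=n\EE[X_1]+o(n)$; see \cite{Lou,CL}. It remains to apply Theorem \ref{t:main}.
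\end{proof}

\begin{corollary}\label{c:discrete}
For every $\varepsilon\in(0,1/2)$ there are $k_0,c,C>0$ such that $\PP(W_n\le cn)\le Ce^{-cn}$ holds for all $n$ under $U\{j,k\}$, whenever $k\ge k_0$ and $\varepsilon\le j/k\le1-\varepsilon$.
\end{corollary}

\begin{proof}
For $b\in[\varepsilon,1-\varepsilon]$ let $\delta(b)$ be the constant of Theorem \ref{t:main} for $U(0,b]$. The distribution functions of $U\{j,k\}$ and $U(0,b]$ differ by at most $(1/k+|j/k-b|)/\varepsilon$. Finitely many of the open intervals with centre $b$ and radius $\varepsilon\delta(b)/2$ cover $[\varepsilon,1-\varepsilon]$. For large $k$, the input $U\{j,k\}$ therefore defines a $\delta(b)$-run for one of these finitely many $b$.
\end{proof}

\subsection{Proof of Proposition \ref{p:unbalanced}}
For the rest of this section we fix a balanced stationary limit and work towards a contradiction. Let $N_t$ be the number of active bins after step $t$. The first three lemmas show that the active bins move through cycles of finite mean length.

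\begin{lemma}\label{l:finite}
Almost surely $N_t<\infty$ for all $t$.
\end{lemma}

\begin{proof}
We consider time $0$. Call an active bin a \emph{record} if its gap exceeds the gaps of all older active bins. Fix $c\in(a,b)$ and $g\in(0,1)$. Let $R(g,c)$ be the number of records whose gap $y$ satisfies $m<y-g$ and $y\le c$, and for which no active bin has a gap in $[y-g,y)$.

Suppose that $X_1\in(y-g,y)$ for such a record. Every other active bin into which the item fits has a gap larger than $y$, and is therefore younger than the record. By Proposition \ref{p:limit} d) the item goes to the record, so that $0<G_1-X_1<g$. The intervals $(y-g,y)$ belonging to different records are disjoint, they lie in $(a,c]$, and they are $\mathcal G_0$-measurable. Hence \eqref{e:balance} gives
\[
f_c\,g\,\EE[R(g,c)]\le\PP(0<G_1-X_1\le g)\le Kg .
\]
By Proposition \ref{p:limit} a) the active gaps can accumulate only at $m$. So as $g\downarrow0$, $R(g,c)$ increases to the number of all records with gap at most $c$. This number thus has mean at most $K/f_c$, and it is almost surely finite for all rational $c\in(a,b)$.

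Suppose that $N_0=\infty$. Then $m<b$, and we can choose a rational $c\in(m,b)$. Only finitely many active gaps exceed $c$, so there are only finitely many records in all. On the other hand, for each $s$ there are active bins with label at most $s$. By Proposition \ref{p:limit} a) one of them has the largest gap, and this bin is a record. So there are infinitely many records, a contradiction.
\end{proof}

\begin{lemma}\label{l:positive}
Almost surely $m>a$.
\end{lemma}

\begin{proof}
On $\{m=a\}$ every item exceeds $m$ and goes to a labelled bin. So labelled bins exist, and by Lemma \ref{l:rec} infinitely many of them have negative labels. By Lemma \ref{l:finite} one of these is no longer active at time $0$. Its gap is positive by Proposition \ref{p:limit} a), so $0<G_t-X_t\le a$ for some $t$. As $F(a)=0$, this has probability zero by \eqref{e:balance}.
\end{proof}

We say that a \emph{cycle} is completed at each time $t$ with $N_t=0$, and we put
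\[
\sigma=\inf\{t\ge1:N_t=0\}.
\]

\begin{lemma}\label{l:cycle}
Let $\zeta_0$ be a bounded measurable function of the stationary limit, and let $\zeta_t$ be its shifts. Then
\begin{equation}\label{e:cycle}
\EE[\zeta_1]=\EE\Bigl[\,\sum_{t=1}^\sigma\zeta_t\,;\,N_0=0\Bigr].
\end{equation}
In particular $\EE[\sigma;N_0=0]=1$.
\end{lemma}

\begin{proof}
Let $H_t=\{N_u>0\text{ for all }u\le t\}$. We first show that $\PP(H_0)=0$. Since $H_1\subset H_0$ and both events have the same probability, they agree almost surely. By Lemmas \ref{l:finite} and \ref{l:positive},
\[
\Psi_t=\sum_{s\text{ active}}\bigl\lceil Y_t(s)/m\bigr\rceil
\]
is a finite integer. Suppose that $\PP(H_0)>0$, and let $j$ be minimal with $\PP(H_0,\Psi_0=j)>0$.

On $H_0$ there is an active bin at time $0$, with gap $y$ say, and $m<b$. Given $\mathcal G_0$, the item $X_1$ lies in $(m,\min\{y,b\})$ with positive probability. In that case it goes to an active bin, and $\Psi_1<\Psi_0$. Hence $\PP(H_1,\Psi_1<j)>0$, which by stationarity contradicts the minimality of $j$.

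So almost surely there is exactly one $t\ge1$ such that $N_{1-t}=0$ and $N_u>0$ for $1-t<u\le0$. We decompose $\EE[\zeta_1]$ according to this $t$ and shift time by $t-1$. This gives
\[
\EE[\zeta_1]=\sum_{t\ge1}\EE[\zeta_t;\,N_0=0,\ \sigma\ge t].
\]
Taking $\zeta_0=1$ yields $\EE[\sigma;N_0=0]=1$, and then \eqref{e:cycle} follows from Fubini's theorem.
\end{proof}

Formula \eqref{e:cycle} is the usual cycle formula of Kac. Its consequence for the length of a cycle restricts the threshold severely. A bin whose gap lands just above $m$ stays active for a very long time, and so such landings must be impossible.

\begin{lemma}\label{l:threshold}
Almost surely there is no integer $k\ge1$ with $km<1-m<kb$.
\end{lemma}

\begin{proof}
Fix $k$, let $E=\{km<1-m<kb\}$, and suppose that $\PP(E)>0$. The event $E$ is shift-invariant, so \eqref{e:cycle} with $\zeta_0=\one_E$ gives
\begin{equation}\label{e:kac}
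0<\EE[\sigma;\,E,\ N_0=0]=\PP(E)\le1 .
\end{equation}
We condition on $\mathcal G_0$ and work on $E\cap\{N_0=0\}$. Put
\[
U=1-m-(X_1+\dots+X_k).
\]
The point $(1-m)/k$ lies in $(m,b)$, and $f$ is bounded below near it. Restricting $X_1,\dots,X_{k-1}$ to a small neighbourhood of this point and integrating over $X_k$, we find $\kappa,u_0>0$, depending on $m$, such that
\[
\PP\bigl(X_1,\dots,X_k>m,\ U\in du\mid\mathcal G_0\bigr)\ge\kappa\,du\qquad\text{on }(0,u_0).
\]

Suppose that $X_1,\dots,X_k>m$ and $U>0$. As no bin is active at time $0$, Proposition \ref{p:limit} d) shows that $X_1$ opens a bin and that $X_2,\dots,X_k$ join it. This bin is active at the times $1,\dots,k$, and at time $k$ its gap is $m+U$. By Proposition \ref{p:limit} c) it receives no further item until one from $(m,m+U)$ arrives. At each step this has probability at most $KU$. Thus $\EE[\sigma\mid\mathcal G_k]\ge1/(KU)$, and consequently
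\[
\EE[\sigma\mid\mathcal G_0]\ge\int_0^{u_0}\frac{\kappa}{Ku}\,du=\infty
\]
on $E\cap\{N_0=0\}$. This contradicts \eqref{e:kac}.
\end{proof}

We now compute the net drift over one cycle. For $\theta>0$ put $\varphi_\theta(g)=(g-\theta)^+$ and
\[
S_t=\sum_{s\text{ active}}\varphi_\theta(Y_t(s)).
\]
By Proposition \ref{p:limit} c) and d),
\begin{equation}\label{e:split}
\Delta_t\varphi_\theta=(S_t-S_{t-1})+I_t-D_t,
\end{equation}
where
\[
I_t=\varphi_\theta(G_t-X_t)\one_{\{X_t>m,\ G_t-X_t\le m\}},\qquad
D_t=\bigl(\varphi_\theta(G_t)-\varphi_\theta(G_t-X_t)\bigr)\one_{\{X_t<m\}} .
\]
Here $I_t$ is the weight that a new or active bin brings into the lower tier, and $D_t$ is the weight removed from that tier by a small item.

The differences $S_t-S_{t-1}$ are bounded. They sum to zero over a complete cycle, because $S$ vanishes at both of its ends. By \eqref{e:cycle} they therefore have mean zero. Furthermore $\varphi_\theta$ is convex with $\varphi_\theta(0)=0$, and $G_t\ge X_t$, so $D_t\ge\varphi_\theta(X_t)\one_{\{X_t<m\}}$. For an event $H$ determined by $m$ define
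\[
d_\theta(H)=\EE[I_1;H]-\EE[\varphi_\theta(X_1);\,X_1<m,\ H].
\]
The limit is balanced, so \eqref{e:cycle} and \eqref{e:split} give, for every $\theta>0$,
\begin{equation}\label{e:drift}
0=\EE\Bigl[\,\sum_{t=1}^\sigma\Delta_t\varphi_\theta\,;\,N_0=0\Bigr]\le d_\theta(m=1/2)+d_\theta(m\ne1/2).
\end{equation}
It remains to find a $\theta$ for which the right hand side is negative.

\subsection{Special Case}
The threshold $m=1/2$ describes the regime in which each large item opens a bin and the small items fill the resulting gaps. This is the only place where Assumption B) is used.

\begin{lemma}\label{l:half}
We have $d_\theta(m=1/2)\le0$ for all $\theta>0$. If $\PP(m=1/2)>0$, the inequality is strict for all sufficiently small $\theta$.
\end{lemma}

\begin{proof}
On $\{m=1/2\}$ an active bin would have a gap larger than $1/2$ and contain an item larger than $1/2$. So there are no active bins, every item larger than $1/2$ opens a new bin, and $I_1=\varphi_\theta(1-X_1)\one_{\{X_1>1/2\}}$. Since $X_1$ is independent of $m$,
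\[
d_\theta(m=1/2)=-\PP(m=1/2)\int_0^{1/2}\varphi_\theta(x)\bigl(f(x)-f(1-x)\bigr)\,dx .
\]
By B) the integral is non-negative, and it has a strictly positive limit as $\theta\downarrow0$.
\end{proof}

\subsection{General Case}
For the other thresholds we look just below the largest value that occurs. Gaps of this size are used up at a positive rate, while Lemma \ref{l:threshold} cuts off their supply.

\begin{lemma}\label{l:general}
If $\PP(m\ne1/2)>0$, then $d_\theta(m\ne1/2)<0$ for some $\theta>0$.
\end{lemma}

\begin{proof}
Let $m^*$ be the essential supremum of $\min\{m,b\}$ on $\{m\ne1/2\}$. By Lemma \ref{l:positive} we have $m^*>a$. We take $\theta\in(a,m^*)$ so close to $m^*$ that $(\theta,m^*)$ contains no reciprocal of an integer. By A) and the choice of $m^*$,
\begin{equation}\label{e:out}
\EE[\varphi_\theta(X_1);\,X_1<m,\ m\ne1/2]=\EE\Bigl[\int_\theta^1(x-\theta)\one_{\{x<m\}}f(x)\,dx\,;\,m\ne1/2\Bigr]>0 .
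\end{equation}

\textit{Step 1:} Suppose that $m\ne1/2$ and $I_1>0$. Then $X_1$ goes to a new or an active bin. Afterwards this bin contains a finite number $k\ge1$ of items, all from $(m,b)$, and its gap $y=G_1-X_1$ lies in $(\theta,m]$. In particular $m<b$, so that $m\le m^*$, and
\[
1-kb<y\le m,\qquad\theta<y<1-km .
\]
The first chain gives $1-m<kb$. By Lemma \ref{l:threshold} we must then have $km\ge1-m$, that is, $m\ge1/(k+1)$. The second chain now yields
\[
\theta<1-km\le\frac1{k+1}\le m\le m^* .
\]
By the choice of $\theta$, this forces
\begin{equation}\label{e:exception}
m=m^*=\frac1{k+1}<b,\qquad k\ge2,
\end{equation}
where $k=1$ is excluded because $m\neq1/2$. Consequently $\EE[I_1;m\ne1/2]=0$, and the lemma follows from \eqref{e:out}, unless $m^*=1/(k+1)<b$ for some $k\ge2$ and $p:=\PP(m=m^*)>0$.

\textit{Step 2:} In this remaining case put $\eta=m^*-\theta$. Suppose again that $m\ne1/2$ and $I_1>0$, so that \eqref{e:exception} holds. Before step $1$ the receiving bin was active and contained $k-1\ge1$ items larger than $m^*$. Hence $G_1<1-(k-1)m^*=2m^*$. Together with $X_1>m^*$ and $G_1-X_1>m^*-\eta$, this gives
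\[
m^*<X_1<m^*+\eta,\qquad 2m^*-\eta<G_1<2m^* .
\]
Let $Q_\eta\in\mathcal G_0$ be the event that at time $0$ some active bin has a gap in $(2m^*-\eta,2m^*)$. Since $N_0<\infty$, we have $\PP(Q_\eta)\to0$ as $\eta\downarrow0$. Using $I_1\le\eta$ and the independence of $X_1$ and $\mathcal G_0$, we obtain
\[
\EE[I_1;m\ne1/2]\le\eta\cdot K\eta\cdot\PP(Q_\eta)=o(\eta^2).
\]
On the other hand, the expression in \eqref{e:out} is at least $p\,f_{m^*}\,\eta^2/2$. So $d_\theta(m\ne1/2)<0$ when $\eta$ is small.
\end{proof}

If $m=1/2$ almost surely, Lemma \ref{l:half} makes the right hand side of \eqref{e:drift} negative for small $\theta$. Otherwise we take $\theta$ from Lemma \ref{l:general}. Then the second term in \eqref{e:drift} is negative, and the first is non-positive by Lemma \ref{l:half}. In both cases \eqref{e:drift} fails. This completes the proof of Proposition \ref{p:unbalanced}, and with it the proof of Theorem \ref{t:main}.\qed

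\begin{remark}
The constants in Theorem \ref{t:main} come from a compactness argument and are not explicit. We also do not prove that $W_n/n$ converges. Corollary \ref{c:discrete} leaves open the regimes $j/k\to0$ and $j/k\to1$. Some restriction is necessary there, since the expected waste is bounded for small $j$ and for $j=k-2$ \cite{CCG,KRS,AM}. Locating the two transitions would require a quantitative form of Lemma \ref{l:threshold}, in which the divergent integral is cut off at the mesh size $1/k$.
\end{remark}

\section*{Appendix}
The first fact is a form of the Poincar\'e recurrence theorem.

\begin{lemma}\label{l:rec}
Let $(E_s)_{s\in\mathbb Z}$ be a stationary sequence of events. Almost surely, either none of them occurs, or $E_s$ occurs for infinitely many $s<0$.
\end{lemma}

\begin{proof}
The events ``$s$ is the smallest index for which $E_s$ occurs'' are disjoint and have equal probabilities. So they all have probability zero.
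\end{proof}

The second is the Azuma--Hoeffding inequality \cite{Az}, applied to the centred steps $\xi_i-\EE[\xi_i\mid\mathcal H_{i-1}]$, which are bounded by $2\beta$.

\begin{lemma}\label{l:azuma}
Let $(\xi_i)_{i\ge1}$ be adapted to a filtration $(\mathcal H_i)_{i\ge0}$, with $|\xi_i|\le\beta$ and $\EE[\xi_i\mid\mathcal H_{i-1}]\ge\mu>0$. Then
\[
\PP\bigl(\xi_1+\dots+\xi_l\le\mu l/2\bigr)\le\exp\Bigl(-\frac{\mu^2l}{32\beta^2}\Bigr)\qquad\text{for all }l\ge1 .
\]
\end{lemma}

\end{document}
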